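\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[left=2.8cm,right=2.8cm,bottom=3.1cm,top=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathcal T}
\newcommand{\X}{\mathcal X}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\red}{red}

\title[Rational points on Ptolemy varieties]{Rational points on Ptolemy varieties and Hilbert's tenth problem}
\author{Claude}
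\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $\SL(2,\C)$-representations of a $3$-manifold group can be computed, for instance from the triangulation independent Ptolemy varieties of Goerner and Zickert. We show that their arithmetic is nevertheless arbitrary. Given a quasi-projective variety $V$ over $\Q$ and an integer $D$, we construct a hyperbolic knot whose parabolic characters of degree at most $D$ are exactly the points of $V$ of degree at most $D$. We also construct a closed hyperbolic homology sphere for which the same holds for all non-trivial characters. It follows that deciding whether such a manifold has a non-trivial representation in $\SL(2,F)$, or whether the Ptolemy variety of a hyperbolic knot has an $F$-point, is equivalent to Hilbert's tenth problem over the number field $F$. In addition, we prove that no algorithm decides whether a closed hyperbolic homology sphere has a non-trivial representation in $\SL(2,\Z[1/6])$.
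\end{abstract}
\maketitle

\section{Introduction}
The Ptolemy coordinates of Garoufalidis, Thurston and Zickert~\cite{GTZ} describe representations of a $3$-manifold with an ideal triangulation $\T$ by polynomial equations with integer coefficients. Goerner and Zickert~\cite{GZ} refined these equations to a variety $\overline P(\T)_{\red}$ that does not depend on $\T$ and misses no irreducible boundary-unipotent representation. This gives an algorithm for finding all such representations over $\C$. Since the equations are integral, one also wants to know over which fields and rings the representations are defined. For isolated representations this can be read off from a primary decomposition. For components of positive dimension it is a Diophantine problem, and such components already occur for $93$ of the $2977$ knots with at most $12$ crossings~\cite{CKKY}.

Our goal is to show that every Diophantine problem arises in this way, both for hyperbolic knots in $S^3$ and for closed hyperbolic manifolds.

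All varieties are reduced, quasi-projective and defined over $\Q$, but need not be irreducible. The \emph{degree} of a point is the degree over $\Q$ of its field of definition. The \emph{degree} of a representation in $\SL(2,\C)$ is the degree of its character, i.e.~of the field generated by its traces.

Let $K\subset S^3$ be a knot with group $\pi(K)$, meridian $\mu$ and longitude $\lambda$. Following Riley~\cite{Riley}, we call $\rho\colon\pi(K)\to\SL(2,\C)$ \emph{parabolic} if it is non-abelian and $\tr\rho(\mu)=2$. It is \emph{boundary-unipotent} if also $\tr\rho(\lambda)=2$. We write $\X(K)$ for the variety of parabolic characters. If $M$ is an integral homology sphere, we write $\X(M)$ for the variety of characters of non-trivial representations of $\pi_1(M)$. These are exactly the irreducible characters, since $\pi_1(M)$ is perfect.

\subsection{Motivation: Murphy's law}
Kapovich and Millson~\cite{KM} proved that every singularity over $\Q$ occurs, up to a smooth factor, in the $\SL(2,\C)$-character scheme of a closed $3$-manifold. Their theorem describes an open subset of the character scheme. It gives no information about the remaining components, so it cannot be used to show that a representation over a given field fails to exist. Rapinchuk~\cite{Rapinchuk} obtained a global result, but his groups have property (T), and the dimension of the representations depends on the variety. For $3$-manifolds, global control is known when the target is a finite simple group. There Kuperberg and Samperton~\cite{KS1,KS2} showed that the existence of a non-trivial representation of a homology sphere, or of a non-trivial coloring of a knot, is NP-complete.

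We also make no attempt to describe the unwanted components. Instead we arrange that they have no points of small degree. The mechanism goes back to Hodgson's theorem that a one-cusped hyperbolic manifold has only finitely many Dehn fillings with trace field of bounded degree (see~\cite{LongReid,Jeon,GJ}). That theorem concerns the geometric representation. We apply the underlying height argument to all representations at once, and use it to impose relations on a knot group.

\subsection{Statement of results}
\begin{theorem}\label{thm:Universal}
Let $V$ be a variety and let $D\geq1$. There exist an open subset $U\subset V$ containing all points of degree at most $D$, a hyperbolic knot $K\subset S^3$, a closed hyperbolic integral homology sphere $M$, and closed embeddings over $\Q$
\begin{equation}
U\hookrightarrow\X(K),\qquad U\hookrightarrow\X(M),
\end{equation}
whose images contain all points of degree at most $D$. In particular,
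\begin{equation}\label{eq:SamePoints}
V(F)=\X(K)(F)=\X(M)(F)\qquad\text{whenever }[F:\Q]\leq D.
\end{equation}
For any field $F\supset\Q$, the points of $U(F)$ correspond to representations in $\SL(2,F)$, and for $K$ these are boundary-unipotent. Moreover, $K$ and $M$ can be computed from $V$ and $D$.\qed
\end{theorem}

\begin{theorem}\label{thm:Fields}
Let $F$ be a number field. Each of the following decision problems can be reduced to each of the others.
\begin{enumerate}[label=(\roman*)]
\item Does a given polynomial with integer coefficients have a zero over $F$?
\item Does a given closed hyperbolic homology sphere have a non-trivial representation in $\SL(2,F)$?
\item Does a given hyperbolic knot have a parabolic representation in $\SL(2,F)$?
\item Given an ideal triangulation $\T$ of a hyperbolic knot exterior, does $\overline P(\T)_{\red}$ have an $F$-point?\qed
\end{enumerate}
\end{theorem}

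Problem (i) is Hilbert's tenth problem over $F$. A negative solution for $F=\Q$ is given in the recent preprint~\cite{OpenAI}. Granting it, problems (ii)--(iv) are undecidable over $\Q$. None of our proofs use~\cite{OpenAI}, and the next result is unconditional.

\begin{theorem}\label{thm:Integral}
There is no algorithm that decides whether a closed hyperbolic homology sphere has a non-trivial representation in $\SL(2,\Z[1/6])$. There is also no algorithm that decides whether a hyperbolic knot has a parabolic representation in $\SL(2,\Z[1/6])$.\qed
\end{theorem}

The topological input is the following result, which says that parabolic representations of bounded degree cannot tell knot groups from other groups of weight one.

\begin{theorem}\label{thm:Groups}
Let $\Gamma$ be a finitely presented group which is normally generated by an element $\gamma$, and let $D\geq 1$. There exist a hyperbolic knot $K$ and an epimorphism $\phi\colon\pi(K)\to\Gamma$ with $\phi(\mu)=\gamma$, such that the projection to $\PSL(2,\C)$ of every parabolic representation of $K$ of degree at most $D$ factors through $\phi$.\qed
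\end{theorem}

\begin{remark}
We say nothing about characters of degree greater than $D$. For knots we also say nothing about representations that are not parabolic.
\end{remark}

\subsection{The construction - an overview}
The knot and the homology sphere of Theorem~\ref{thm:Universal} are built as follows.
\begin{itemize}[leftmargin=0.8in,rightmargin=0.2in]
\item[Step 0:] Rewrite the equations of $V$ as conditions on products of elementary matrices (Section~\ref{sec:Encoding}).
\item[Step 1:] Turn these conditions into the relations of a group $\Gamma$, and find a knot group that maps onto $\Gamma$ (Section~\ref{sec:Systems}).
\item[Step 2:] Choose finitely many pairs of meridians with equal images in $\Gamma$. Bring the two strands of each pair together and insert a long twist. This keeps the representations coming from $\Gamma$ and destroys all others of small degree (Sections~\ref{sec:Twisting} and~\ref{sec:Realization}).
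\item[Step 3:] Insert one more twist to make the knot hyperbolic.
\item[Step 4:] For $M$, perform steps 1--3 with the cusp shape as an additional free parameter, and then do a long Dehn filling (Section~\ref{sec:Filling}).
\end{itemize}

\section{Parabolic matrices, boundary tori and heights}
This section collects standard facts.

\subsection{Parabolic matrices}
For $u,v\in\C^2$ let $\langle v,u\rangle=\det(v,u)$. For $v\neq0$ define $n(v)\in\SL(2,\C)$ by $n(v)u=u+\langle v,u\rangle v$ (compare~\cite{IK}). Every non-trivial unipotent matrix has this form, with $v$ unique up to sign, and $An(v)A^{-1}=n(Av)$ for $A\in\SL(2,\C)$.

\begin{lemma}\label{lemma:Trace}
If $h=n(v)n(u)^{-1}$, then $\tr h-2=\langle v,u\rangle^2=\langle v,hv\rangle$. The matrices $n(v)$ and $n(u)$ commute if and only if $\tr h=2$.
\end{lemma}
\begin{proof}
Let $s=\langle v,u\rangle$. Then $hv=(1+s^2)v+su$ and $hu=sv+u$. If $s\neq0$, then $(v,u)$ is a basis and the result follows. If $s=0$, both matrices lie in the same one-parameter unipotent subgroup.
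\end{proof}

The image of a parabolic representation contains two non-commuting unipotent matrices, so it is Zariski dense in $\SL(2,\C)$.

Define polynomials by $U_0=0$, $U_1=1$ and $U_{k+1}(t)=tU_k(t)-U_{k-1}(t)$. Then $U_k$ has degree $k-1$ for $k\geq1$, and $U_k(l+l^{-1})=(l^k-l^{-k})/(l-l^{-1})$. If $A\in\SL(2,\C)$ has trace $t$, then
\begin{gather}
A^k=U_k(t)A-U_{k-1}(t)I,\label{eq:Power}\\
U_{k-j}(t)A^i-U_{k-i}(t)A^j+U_{j-i}(t)A^k=0\qquad\text{for }i<j<k.\label{eq:ThreeTerm}
\end{gather}
It is enough to check both identities for diagonal $A$.

\subsection{The Ptolemy variety of a knot}
\begin{lemma}\label{lemma:Ptolemy}
Let $\T$ be an ideal triangulation of the exterior of $K$ and let $F\subset\C$ be a number field. The $F$-points of $\overline P(\T)_{\red}$ correspond bijectively to the boundary-unipotent points of $\X(K)(F)$.
\end{lemma}
\begin{proof}
A representation of $\pi(K)$ which is trivial on the boundary is trivial. Since there is only one cusp, its decorations are totally degenerate. By~\cite[Thm.~1.4, Sec.~6.2]{GZ}, the complex points of $\overline P(\T)_{\red}$ therefore correspond bijectively to irreducible boundary-unipotent characters. Ptolemy coordinates are determinants of the vectors of a decoration, so the bijection commutes with the field automorphisms of $\C$. Now take the points fixed by all automorphisms over $F$.
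\end{proof}

\subsection{Boundary tori}
The next lemma is a form of the symplectic property of peripheral eigenvalues; see~\cite{NZ,CCGLS}.

\begin{lemma}\label{lemma:Isotropic}
Let $E$ be the exterior of a link $K\cup\eta$, and consider a holomorphic family of $\SL(2,\C)$-representations of $\pi_1(E)$ over a small polydisk. Suppose that the meridian of $K$ is always non-trivial and unipotent, and that the longitude of $\eta$ always has distinct eigenvalues. Let $m$ and $l$ be the eigenvalues of the meridian and the longitude of $\eta$ on a common eigenvector. Then $dl\wedge dm=0$.
\end{lemma}
\begin{proof}
Two tangent vectors $\partial_1,\partial_2$ at a point $\rho$ give cocycles $c_i(g)=(\partial_i\rho(g))\rho(g)^{-1}$ with values in $\mathfrak{sl}(2,\C)$. The class $\tr(c_1\cup c_2)\in H^2(E;\C)$ vanishes on $[\partial E]$. To compute its value on one boundary torus we may conjugate the family by a holomorphic family of matrices, since this changes the $c_i$ by coboundaries. On the torus around $K$ we may thus assume that the family is upper triangular with diagonal $\pm1$. The $c_i$ are then strictly upper triangular, and the value is $0$. On the torus around $\eta$ we may assume that the family is diagonal. The value is then $\pm2(d\log l\wedge d\log m)(\partial_1,\partial_2)$.
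\end{proof}

\subsection{Heights}\label{sec:Heights}
Let $\hgt$ denote the absolute logarithmic Weil height on $\overline\Q$ (see~\cite[Ch.~1]{BG}). Fix $D\geq1$. By the theorems of Northcott and Kronecker one can compute $\epsilon>0$ and a positive integer $N$ such that every $l\neq 0$ of degree at most $2D$ satisfies
\begin{equation}\label{eq:Gap}
l^N=1\qquad\text{or}\qquad\hgt(l)\geq\epsilon.
\end{equation}
This applies to all eigenvalues in a representation of degree at most $D$. For $D=1$ we take $N=12$. Let $\Theta$ be the finite set $\{l+l^{-1}\mid l^N=1\}$.

\begin{definition}
A polynomial $P\in\overline\Q[X,Y]$ is \emph{non-vertical} if $P(c,Y)$ is a nonzero polynomial for every $c\in\overline\Q$.
\end{definition}
Note that products of non-vertical polynomials are non-vertical.

\begin{lemma}\label{lemma:Height}
If $P$ is non-vertical, one can compute a constant $C$ such that $\hgt(Y)\leq C(\hgt(X)+1)$ for all algebraic solutions of $P(X,Y)=0$.
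\end{lemma}
\begin{proof}
The number $Y$ is a root of a nonzero polynomial whose coefficients are fixed polynomials in $X$. The height of a root exceeds the projective height of the coefficients by at most $\log2$.
\end{proof}

\section{Twisting}\label{sec:Twisting}
We now study what a long twist on two strands does to parabolic representations of bounded degree.

\subsection{Twisting balls}
\begin{definition}
A \emph{twisting ball} for an oriented knot $K$ is a ball $B=\Delta\times[-1,1]$, with $\Delta$ a disk, that meets $K$ in two oppositely oriented arcs $\{p_1,p_2\}\times[-1,1]$.
\end{definition}

Let $H$ be the fundamental group of the complement of $K\cup\operatorname{int}B$. Choose an arc $\sigma\subset\Delta$ separating $p_1$ from $p_2$. Let $a,b\in H$ be the positively oriented meridians in $\Delta\times\{1\}$ on the two sides of $\sigma$, based at the end of $\sigma$ for which $\partial\Delta$ represents $ab^{-1}$. Let $a',b'$ be their copies in $\Delta\times\{-1\}$. Then $ab^{-1}=a'b'^{-1}$, and the element
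\begin{equation}
g=a^{-1}a'=b^{-1}b'
\end{equation}
is represented by the boundary of the disk $\sigma\times[-1,1]$. The group $\pi(K)$ is the quotient of $H$ by the relation $g=1$.

Twisting $j$ times along this disk is a homeomorphism of $(B,B\cap K)$. It gives $B$ a new product structure, in which the roles of $a,b,a',b'$ are played by
\begin{equation}
a,\qquad b_j=g^jbg^{-j},\qquad a',\qquad b_j'=g^jb'g^{-j}.
\end{equation}
Let $\eta_j$ be the boundary of the middle disk of the new product structure, pushed slightly into $B$. It is unknotted and has linking number zero with $K$. The exterior of $K\cup\eta_j$ is obtained from the exterior of $K\cup B$ by gluing the top pair of pants to the bottom one. Its fundamental group is therefore
\begin{equation}
G_j=\langle H,t\mid tat^{-1}=a',\ tb_jt^{-1}=b_j'\rangle,
\end{equation}
where $t$ is the meridian of $\eta_j$. The longitude of $\eta_j$ is $h_j=ab_j^{-1}=a'b_j'^{-1}$.

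\begin{definition}
The knot $K_{j,k}\subset S^3$ is obtained from $K$ by the surgery on $\eta_j$ that imposes $t=h_j^k$. In other words, we insert $k$ full twists along $\eta_j$.
\end{definition}

The knots $K$ and $K_{j,k}$ coincide outside $B$, and $\pi(K_{j,k})$ is the quotient of $H$ by
\begin{equation}\label{eq:TwistRelations}
a'=h_j^kah_j^{-k},\qquad b_j'=h_j^kb_jh_j^{-k}.
\end{equation}
We say that a homomorphism on $\pi(K)$ and a homomorphism on $\pi(K_{j,k})$ \emph{agree outside $B$} if they have the same pullback to $H$. Each then determines the other, and they have the same image.

\begin{lemma}\label{lemma:Keep}
Let $\phi\colon\pi(K)\to\Gamma$ be a homomorphism with $\phi(a)=\phi(b)$. For all $j$ and $k$ there is a homomorphism $\phi'\colon\pi(K_{j,k})\to\Gamma$ that agrees with $\phi$ outside $B$. It takes the same values as $\phi$ on the meridian and the longitude.
\end{lemma}
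\begin{proof}
The pullback of $\phi$ to $G_j$ kills $t$, $g$ and $h_j$, so it descends to $\pi(K_{j,k})$. The longitude of $K$ is null-homologous in the exterior of $K\cup\eta_j$, so it is also the longitude of $K_{j,k}$.
\end{proof}

\subsection{Representations outside the ball}
Let $R$ be the variety of tuples $(\rho,v,u,v',u')$, where $\rho\colon H\to\SL(2,\C)$ is a representation taking $a,b,a',b'$ to $n(v),n(u),n(v'),n(u')$. Consider the regular functions
\begin{equation}
s_j=\langle v,\rho(g)^ju\rangle,\qquad X_j=\tr\rho(h_j)=2+s_j^2,\qquad Y=\tr\rho(g)=2+\langle v,v'\rangle^2.
\end{equation}
The components of $R$ may have large dimension, but we have the following.

\begin{lemma}\label{lemma:Dependent}
The functions $X_j$ and $Y$ are algebraically dependent on every irreducible component of $R$ over $\C$.
\end{lemma}
\begin{proof}
If not, there is a holomorphic map from a small bidisk to $R$ on which $dX_j\wedge dY\neq0$ and $X_j\neq\pm2$. Let $u_j=\rho(g)^ju$ and $u_j'=\rho(g)^ju'$. By Lemma~\ref{lemma:Trace},
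\begin{equation}
\langle v,u_j\rangle^2=X_j-2=\langle v',u_j'\rangle^2\neq0.
\end{equation}
After changing the sign of $u'$ if necessary, there is thus a unique $A\in\SL(2,\C)$ with $Av=v'$ and $Au_j=u_j'$. Taking $t$ to $A$ gives a holomorphic family of representations of $G_j$.

Let $l$ and $m$ be the eigenvalues of $\rho(h_j)$ and $A$ on a common eigenvector. Then $A$ differs from $\frac{m-m^{-1}}{l-l^{-1}}\rho(h_j)$ by a scalar matrix, so Lemma~\ref{lemma:Trace} gives
\begin{equation}
X_j=l+l^{-1},\qquad Y=2+\langle v,Av\rangle^2=2+(X_j-2)^2\Big(\frac{m-m^{-1}}{l-l^{-1}}\Big)^2.
\end{equation}
Since $dl\wedge dm=0$ by Lemma~\ref{lemma:Isotropic}, we get $dX_j\wedge dY=0$. This is a contradiction.
\end{proof}

A relation of the form $X_j=\text{const}$ would put no restriction on the amount of twisting. The purpose of the parameter $j$ is to avoid such relations.

\begin{lemma}\label{lemma:NonVertical}
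There exist $j\in\Z$ and a non-vertical polynomial $P$ such that $P(X_j,Y)=0$ at all points of $R$ where $X_j\neq2$.
\end{lemma}
\begin{proof}
The variety $R$ has finitely many components $Z$, all defined over $\overline\Q$. It is enough to show for each $Z$ that all but at most three values of $j$ admit a polynomial that works on $Z$. We may then choose a common $j$ and take the product.

If $Y$ equals a constant $c$ on $Z$, the polynomial $Y-c$ works for all $j$. Assume from now on that $Y$ is non-constant on $Z$. If $X_j$ is non-constant, then by Lemma~\ref{lemma:Dependent} the closure of the image of $(X_j,Y)$ is an irreducible curve which is not a vertical line. Its equation is non-vertical and works for this $j$.

It remains to consider the case where $X_j$, and hence $s_j$, is constant on $Z$ for at least four values of $j$. By~\eqref{eq:ThreeTerm} we have
\begin{equation}\label{eq:sRelation}
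U_{k-j}(Y)s_i-U_{k-i}(Y)s_j+U_{j-i}(Y)s_k=0\qquad\text{for }i<j<k.
\end{equation}
If $s_i$, $s_j$ and $s_k$ are constant, this is a polynomial identity in $Y$. Since $U_{k-i}$ has larger degree than the other two polynomials, $s_j=0$. Hence the middle two of the four constants vanish. Applying~\eqref{eq:sRelation} to these two indices and an arbitrary third shows that every $s_j$ vanishes on $Z$. Then $X_j=2$ on $Z$ for all $j$, and there is nothing to prove.
\end{proof}

\subsection{Long twists}
Recall the integer $N$ and the set $\Theta$ from Section~\ref{sec:Heights}.

\begin{proposition}\label{prop:Twist}
Let $B$ be a twisting ball for $K$ and let $D\geq1$. One can compute integers $j$ and $k_0$ such that the following holds for all $k\geq k_0$ divisible by $N$. Every parabolic representation of $K_{j,k}$ of degree at most $D$ agrees outside $B$ with a parabolic representation $\rho$ of $K$, and $\tr\rho(ab^{-1})\in\Theta$.
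\end{proposition}
\begin{proof}
Let $j$ and $P$ be as in Lemma~\ref{lemma:NonVertical}. Let $\rho$ be the pullback to $H$ of a parabolic representation of $K_{j,k}$ of degree at most $D$. It gives a point of $R$. Write $h=\rho(h_j)$, and let $X$ and $Y$ be the values of $X_j$ and $Y$ at this point. By~\eqref{eq:TwistRelations} we have $v'=\pm h^kv$, so~\eqref{eq:Power} and Lemma~\ref{lemma:Trace} give
\begin{equation}\label{eq:TwistEquation}
Y-2=(X-2)^2U_k(X)^2.
\end{equation}
Let $l$ be an eigenvalue of $h$. By~\eqref{eq:Gap} there are four cases.

If $X=2$, then $\rho(a)$ and $\rho(b_j)$ commute with each other, and hence with $h$.

If $X\neq\pm2$ and $l^N=1$, then $h$ is diagonalizable, so $h^k=I$.

If $X=-2$, then $Y=2+16k^2$ is a root of the nonzero polynomial $P(-2,Y)$. This is impossible for large $k$.

If $\hgt(l)\geq\epsilon$, we rewrite~\eqref{eq:TwistEquation} as
\begin{equation}
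l^{2k}+l^{-2k}=2+\frac{(Y-2)(X+2)}{X-2}.
\end{equation}
We have $X=l+l^{-1}$ and $P(X,Y)=0$. By Lemma~\ref{lemma:Height}, the height of the right-hand side is at most $C_1(\hgt(l)+1)$. It follows that $2k\hgt(l)=\hgt(l^{2k})\leq C_2(\hgt(l)+1)$, where $C_1$ and $C_2$ depend only on $P$. Hence $2k\leq C_2(1+1/\epsilon)$, which again is impossible for large $k$.

For large $k$ we are thus in one of the first two cases. In both, $X\in\Theta$ and $\rho(a')=\rho(a)$. Hence $\rho(g)=1$, so $\rho$ descends to $\pi(K)$ and $\rho(ab^{-1})=h$. Finally, $j$ and $P$ can be found by elimination theory, and the bounds on $k$ are explicit in terms of $P$.
\end{proof}

\section{Knots with prescribed representations}\label{sec:Realization}
Proposition~\ref{prop:Twist} only imposes a condition on one trace. We first show that finitely many such conditions force a representation to factor through $\Gamma$.

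\begin{lemma}\label{lemma:Finite}
Let $\phi\colon\pi(K)\to\Gamma$ be an epimorphism onto a finitely presented group. One can compute elements $g_1,\dots,g_r\in\ker\phi$ such that every parabolic representation $\rho$ with
\begin{equation}\label{eq:TraceCondition}
\tr\rho(\mu g_i\mu^{-1}g_i^{-1})\in\Theta,\qquad i=1,\dots,r,
\end{equation}
takes $\ker\phi$ into $\{\pm I\}$.
\end{lemma}
\begin{proof}
Suppose first that the condition holds for all elements of $\ker\phi$, and write $\rho(\mu)=n(v)$. Then $A\mapsto2+\langle v,Av\rangle^2$ takes finitely many values on the Zariski closure of $\rho(\ker\phi)$, so this closure is not $\SL(2,\C)$. It is a normal subgroup, since $\rho$ is Zariski dense. Hence it is contained in $\{\pm I\}$.

Each condition is Zariski closed, so finitely many of them imply all the others. To find such a finite set, note that one can enumerate $\ker\phi$ and compute finitely many normal generators for it. Whether the first $r$ conditions force these normal generators to map to $\pm I$ is a first order statement about $\C$, and hence decidable.
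\end{proof}

\begin{lemma}\label{lemma:Hyperbolic}
Every knot $K$ has a twisting ball such that $a=b$ in $\pi(K)$ and such that $K\cup\eta_j$ is a hyperbolic link for all $j$.
\end{lemma}
\begin{proof}
Following Myers~\cite{Myers}, call a compact orientable Haken manifold other than a ball \emph{excellent} if it has no essential spheres, disks, annuli or tori. By~\cite[Thm.~1.1]{Myers}, every properly embedded arc in the exterior of $K$ is homotopic, relative to its endpoints, to an arc with excellent exterior. Apply this to a boundary parallel arc. Extend the resulting arc to $K$, and let $B$ be a regular neighborhood of it. After adding a half twist to the product structure if necessary, $B$ is a twisting ball. Since the arc is homotopic into the boundary torus, $a=b$ in $\pi(K)$.

The exterior of $K\cup B$ is excellent, and its boundary has genus two. For each $j$, this boundary consists of two pairs of pants and three annuli, all incompressible, and gluing the two pairs of pants gives the exterior of $K\cup\eta_j$. By~\cite[Lemma~2.1]{Myers}, gluing an excellent manifold along incompressible subsurfaces of negative Euler characteristic with incompressible complement gives an excellent manifold. The link is therefore hyperbolic by Thurston's hyperbolization theorem~\cite{Thurston}.
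\end{proof}

\begin{theorem}\label{thm:Realization}
Let $\phi_0\colon\pi(K_0)\to\Gamma$ be an epimorphism from a knot group onto a finitely presented group, and let $D\geq1$. One can compute a hyperbolic knot $K$ and an epimorphism $\phi\colon\pi(K)\to\Gamma$ such that
\begin{enumerate}[label=(\roman*)]
\item $\phi$ takes the same values as $\phi_0$ on the meridian and the longitude;
\item the projection to $\PSL(2,\C)$ of every parabolic representation of $K$ of degree at most $D$ factors through $\phi$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $g_1,\dots,g_r\in\ker\phi_0$ be as in Lemma~\ref{lemma:Finite}. Represent them by disjoint embedded arcs from $K_0$ to itself. Regular neighborhoods of the arcs give disjoint twisting balls $B_1,\dots,B_r$, and the pair $(a,b)$ of $B_i$ is conjugate to $(\mu,g_i\mu g_i^{-1})$. In particular, $\phi_0(a)=\phi_0(b)$ for each ball.

For $i=1,\dots,r$, let $K_i$ be obtained from $K_{i-1}$ by twisting in $B_i$ as in Proposition~\ref{prop:Twist}, and let $\phi_i$ be obtained from $\phi_{i-1}$ by Lemma~\ref{lemma:Keep}. The lemma applies at each stage, since the loops $a$ and $b$ of $B_i$ lie outside the other balls.

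Next let $B_{r+1}$ be a twisting ball for $K_r$ as in Lemma~\ref{lemma:Hyperbolic}, and twist once more in the same way. By Thurston's Dehn filling theorem~\cite{Thurston}, the resulting knot $K=K_{r+1}$ is hyperbolic if the last twist is long enough. Let $\phi=\phi_{r+1}$. Then (i) holds by Lemma~\ref{lemma:Keep}.

Let $\rho_{r+1}$ be a parabolic representation of $K$ of degree at most $D$. Proposition~\ref{prop:Twist} successively gives parabolic representations $\rho_r,\dots,\rho_0$ of $K_r,\dots,K_0$, such that $\rho_{i-1}$ and $\rho_i$ agree outside $B_i$. All of them have the same image, so the degree bound persists. For $i\leq r$, the trace of $ab^{-1}$ for the ball $B_i$ lies in $\Theta$ under $\rho_{i-1}$, and hence also under $\rho_0$. Thus $\rho_0$ satisfies~\eqref{eq:TraceCondition}, and its projection equals $\overline\rho\circ\phi_0$ for some $\overline\rho\colon\Gamma\to\PSL(2,\C)$. Since $\phi_{i-1}$ and $\phi_i$ also agree outside $B_i$, it follows by induction that the projection of $\rho_i$ equals $\overline\rho\circ\phi_i$ for all $i$. This proves (ii).

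Only the last twist was not given explicitly. To find one, enumerate the piecewise linear twisting balls for $K_r$ with $a=b$ in $\pi(K_r)$, together with the pairs $(j,k)$ allowed by Proposition~\ref{prop:Twist}. Stop when the twisted knot is hyperbolic, which is decidable~\cite{Kuperberg}. We have shown that the search terminates.
\end{proof}

\section{Dehn filling}\label{sec:Filling}
Let $M_q$ be the integral homology sphere obtained by filling the exterior of a knot $K$ along $\mu\lambda^q$. The next result lets us pass from parabolic representations to arbitrary ones.

\begin{proposition}\label{prop:Filling}
Given $K$ and $D$, one can compute $q_0$ such that the following holds for all $q\geq q_0$ divisible by $N$. Every non-trivial representation of $\pi_1(M_q)$ of degree at most $D$ pulls back to a parabolic representation of $K$.
\end{proposition}
\begin{proof}
Consider the pairs $(l,m)$ of eigenvalues of $\lambda$ and $\mu$ on a common eigenvector, for all representations of $\pi(K)$ in $\SL(2,\C)$. We use two results of Cooper, Culler, Gillet, Long and Shalen~\cite{CCGLS}. First, the Zariski closure of the set of these pairs has dimension at most one. Second, at an ideal point of a curve of characters where $m$ has a pole and $l$ has a finite nonzero value, this value is a root of unity. In particular, the closure contains a line $l=c$ only if $c$ is a root of unity. Let $P(l,m)$ be the product of the equations of the curves in the closure that are not such lines, and of a factor $m-m_0$ for each isolated point $(l_0,m_0)$. Then $P$ is computable and non-vertical, and $P(l,m)=0$ whenever $l$ is not a root of unity.

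Now let $\rho$ be a non-trivial representation of $\pi_1(M_q)$ of degree at most $D$, so that $m=l^{-q}$. If $\hgt(l)\geq\epsilon$, Lemma~\ref{lemma:Height} gives $q\hgt(l)\leq C(\hgt(l)+1)$, which fails for $q>C(1+1/\epsilon)$. For such $q$ we thus have $l^N=1$ by~\eqref{eq:Gap}, and so $m=1$. The image of $\rho$ is non-trivial and perfect, hence non-abelian.
\end{proof}

\section{Elementary systems}\label{sec:Systems}
We now define the groups to which Theorem~\ref{thm:Realization} will be applied. Let
\begin{equation}
x(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad y(t)=\begin{pmatrix}1&0\\-t&1\end{pmatrix},\qquad d(t)=\begin{pmatrix}t&0\\0&t^{-1}\end{pmatrix},
\end{equation}
and let $w=x(1)y(1)x(1)$. One checks that $w=y(1)x(1)y(1)$ and that
\begin{equation}\label{eq:Identities}
wx(t)w^{-1}=y(t),\qquad d(t)=x(t)y(t^{-1})x(t)w^{-1},\qquad d(t)x(s)d(t)^{-1}=x(t^2s).
\end{equation}
Given a word $W$ in letters $\beta,z_0,\dots,z_r$ and a point $\xi\in\C^r$, let $W(\xi)$ be the matrix obtained by substituting
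\begin{equation}\label{eq:Substitution}
\beta\mapsto y(1),\qquad z_0\mapsto x(1/6),\qquad z_i\mapsto x(\xi_i)\quad(i\geq1).
\end{equation}

\begin{definition}
An \emph{elementary system} in the unknowns $\xi_1,\dots,\xi_r$ is a finite set $S$ of such words. Its \emph{solution variety} $\Sol(S)\subset\mathbb A^r$ consists of those $\xi$ for which $W(\xi)$ is upper triangular for all $W\in S$.
\end{definition}

\begin{lemma}\label{lemma:Basic}
Let $L$ and $L'$ be affine linear functions of $\xi$ with integer coefficients. Each of the equations $L=0$ and $LL'=1$ is equivalent to an elementary system.
\end{lemma}
\begin{proof}
The matrices $w$, $x(L)$ and $y(L)$ are given by words. The lower left entries of $y(L)$ and $wx(L)y(L')$ are $-L$ and $LL'-1$.
\end{proof}

\subsection{The group of a system}
Consider the words
\begin{equation}
\gamma=z_0^6,\qquad\omega=\gamma\beta\gamma,\qquad\delta_p=\gamma^p\,\omega z_0^{6/p}\omega^{-1}\,\gamma^p\,\omega^{-1}\quad(p=2,3).
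\end{equation}
By~\eqref{eq:Identities} they evaluate to $x(1)$, $w$ and $d(p)$.

\begin{definition}
The group $\Gamma_S$ has generators $\beta,z_0,\dots,z_r$ and relations
\begin{equation}
\gamma\beta\gamma=\beta\gamma\beta,\qquad[z_i,z_j]=1,\qquad\delta_pz_i\delta_p^{-1}=z_i^{p^2},\qquad[W\gamma W^{-1},\gamma]=1,
\end{equation}
where $0\leq i,j\leq r$, $p\in\{2,3\}$ and $W\in S$.
\end{definition}

For $\xi\in\Sol(S)$, the substitution~\eqref{eq:Substitution} defines a representation $\rho_\xi\colon\Gamma_S\to\SL(2,\C)$. It is irreducible, and
\begin{equation}\label{eq:Recover}
\xi_i=2-\tr\rho_\xi(z_i\beta).
\end{equation}

\begin{lemma}\label{lemma:Gamma}
The group $\Gamma_S$ is perfect and is normally generated by $\gamma$. Every non-abelian representation $\Gamma_S\to\PSL(2,\C)$ taking $\gamma$ to a parabolic element is conjugate to the projection of $\rho_\xi$ for some $\xi\in\Sol(S)$.
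\end{lemma}
\begin{proof}
The first relation says that $\gamma\beta$ conjugates $\gamma$ to $\beta$. If we kill $\gamma$, we thus kill $\beta$ and $\omega$, and the $\delta_p$ become powers of $z_0$. Hence, both in this quotient and in the abelianization, the $\delta_p$ commute with the $z_i$. This gives $z_i^3=z_i^8=1$, so both groups are trivial.

In a representation as in the statement, the $z_i$ commute with $\gamma$, so they lie in the unipotent subgroup containing $\gamma$. The element $\beta$ is parabolic, and its fixed point differs from that of $\gamma$ because the image is non-abelian. After conjugation we have $\gamma\mapsto x(1)$ and $\beta\mapsto y(t)$ with $t\neq0$. The first relation implies that $x(1)y(t)$ takes $\infty$ to $0$, so $t=1$. Also, $z_0\mapsto x(1/6)$ and $z_i\mapsto x(\xi_i)$ for some $\xi$. The last relation says that $W(\xi)$ fixes $\infty$.
\end{proof}

\subsection{The manifolds of a system}
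For commuting elements $\gamma,\gamma'$ of a group $\Gamma$, let $\gamma\wedge\gamma'\in H_2(\Gamma;\Z)$ be the class of the corresponding torus. It is bilinear and alternating on abelian subgroups, and is unchanged by simultaneous conjugation. We need the following case of a theorem of Johnson and Livingston. Their other conditions hold trivially for perfect groups.

\begin{theorem}[\cite{JL}]\label{thm:JL}
Let $\Gamma$ be a finitely generated perfect group normally generated by $\gamma$. If $\gamma'$ commutes with $\gamma$ and $\gamma\wedge\gamma'=0$, there is an epimorphism from a knot group onto $\Gamma$ taking $\mu$ to $\gamma$ and $\lambda$ to $\gamma'$.\qed
\end{theorem}

If $\Gamma$ is finitely presented, such an epimorphism can be found by exhaustive search.

\begin{proposition}\label{prop:Manifolds}
Given an elementary system $S$ and $D\geq1$, one can compute a hyperbolic knot $K$ and a closed hyperbolic integral homology sphere $M$ with the following property. Each of the groups $\pi(K)$ and $\pi_1(M)$ has a family of irreducible representations $\tau_\xi$, $\xi\in\Sol(S)$, such that
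\begin{enumerate}[label=(\roman*)]
\item the matrix entries are polynomials in $\xi$ with coefficients in $\Q$, and in $\Z[1/6]$ if $D=1$;
\item each $2-\xi_i$ is the trace under $\tau_\xi$ of a fixed group element;
\item the representations $\tau_\xi$ of $\pi(K)$ are boundary-unipotent;
\item every parabolic representation of $\pi(K)$, respectively non-trivial representation of $\pi_1(M)$, of degree at most $D$ is conjugate to some $\tau_\xi$.
\end{enumerate}
\end{proposition}
\begin{proof}
By Lemma~\ref{lemma:Gamma} we may apply Theorem~\ref{thm:JL} to $\Gamma_S$ with $\gamma'=1$. Theorem~\ref{thm:Realization} then gives $K$ and $\phi$. Let $\tau_\xi=\rho_\xi\circ\phi$. Properties (i) and (iii) are clear, and (ii) follows from~\eqref{eq:Recover}. By Theorem~\ref{thm:Realization} and Lemma~\ref{lemma:Gamma}, a parabolic representation of degree at most $D$ has, after conjugation, the same projection to $\PSL(2,\C)$ as some $\tau_\xi$. Both take all meridians to matrices of trace $2$, so they are equal. This proves (iv).

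To construct $M$, let $S'$ be the system $S$ with one more unknown $\zeta$, on which no condition is imposed. Let $z$ be the corresponding generator of $\Gamma_{S'}$. Conjugation by $\delta_2$ shows that
\begin{equation}
\gamma\wedge z=\gamma^4\wedge z^4=16\,(\gamma\wedge z).
\end{equation}
Hence Theorem~\ref{thm:JL} applies with $\gamma'=z^{15}\gamma^{-1}$. As above, we obtain a hyperbolic knot $K'$ with representations $\tau_{\xi,\zeta}$, for $(\xi,\zeta)\in\Sol(S)\times\mathbb A^1$, that include all parabolic representations of degree at most $D$ up to conjugation. They satisfy
\begin{equation}
\tau_{\xi,\zeta}(\mu)=x(1),\qquad\tau_{\xi,\zeta}(\lambda)=x(15\zeta-1).
\end{equation}
Choose $q$ as in Proposition~\ref{prop:Filling} for the knot $K'$, and such that $M=M_q$ is hyperbolic. The last condition holds for large $q$ and can be checked~\cite{Thurston,Kuperberg}. The representation $\tau_{\xi,\zeta}$ descends to $\pi_1(M)$ if and only if
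\begin{equation}
\zeta=\frac{q-1}{15q}.
\end{equation}
This value of $\zeta$ gives the family for $M$, and (iv) follows from Proposition~\ref{prop:Filling}. If $D=1$, then $N=12$ and we choose $q$ to be a power of $6$. Then $5$ divides $q-1$, so $\zeta\in\Z[1/6]$.
\end{proof}

\section{Encoding polynomial equations}\label{sec:Encoding}
Lemma~\ref{lemma:Basic} provides addition and inversion, but not multiplication. Since $2st=(s+t)^2-s^2-t^2$, every finite set of integer polynomials is part of a \emph{program}. By this we mean a finite sequence of integer polynomials that starts with $1$ and the variables, and in which each further term is a sum or difference of earlier terms, half of an earlier term, or the square of an earlier term. We introduce an unknown for each term. It remains to express squaring.

\subsection{Points of bounded degree}
As in Hua's identity, a square can be written in terms of inverses. The equations
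\begin{equation}\label{eq:Square}
(1+2t)c_1=1,\qquad(1-2t)c_2=1,\qquad(c_1+c_2)c_3=1,\qquad4s=1-2c_3
\end{equation}
form an elementary system by Lemma~\ref{lemma:Basic}. They are solvable if and only if $t\neq\pm1/2$. In that case the $c_i$ are regular functions of $t$, and $s=t^2$. We shall choose coordinates in which points of small degree never give the excluded values.

Let $\nu$ be an extension of the $2$-adic valuation to $\overline\Q$, with $\nu(2)=1$. For $n\geq0$ let
\begin{equation}
\Phi_n(x_0,\dots,x_n)=\sum_{i=0}^n2^ix_i^{e},\qquad e=n\cdot D!+1.
\end{equation}

\begin{lemma}\label{lemma:Form}
Suppose that $x_0,\dots,x_n$ lie in a field of degree at most $D$ and are not all zero. Then $\Phi_n(x)\neq0$ and $\nu(\Phi_n(x))\leq n+e\min_i\nu(x_i)$.
\end{lemma}
\begin{proof}
The valuations of the nonzero $x_i$ are multiples of $1/D!$. Since $e/D!>n$, the nonzero terms of the sum have distinct valuations $i+e\nu(x_i)$. The valuation of the sum is the smallest of these.
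\end{proof}

\begin{proposition}\label{prop:EncodeField}
Given a variety $V$ and $D\geq1$, one can compute an elementary system $S$ such that $\Sol(S)$ is isomorphic over $\Q$ to an open subset $U\subset V$ containing all points of degree at most $D$.
\end{proposition}
\begin{proof}
Let $V\subset\mathbb P^n$. The functions $2^nx^\alpha/\Phi_n(x)$, where $x^\alpha$ runs through the monomials of degree $e$, embed the open set $\{\Phi_n\neq0\}$ as a closed subset of an affine space. By Lemma~\ref{lemma:Form}, this open set contains all points of degree at most $D$, and their new coordinates have non-negative valuation.

In the new coordinates, $V\cap\{\Phi_n\neq0\}$ is the set where certain integer polynomials $f_1,\dots,f_p$ all vanish and certain integer polynomials $g_0,\dots,g_k$ do not all vanish. Let $f_0=\Phi_k(g_0,\dots,g_k)$. By Lemma~\ref{lemma:Form} again, the open subset where $f_0\neq0$ still contains all points of $V$ of degree at most $D$.

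Choose a program containing $f_0,\dots,f_p$. Let $S$ consist of the linear steps of the program, a copy of~\eqref{eq:Square} for each squaring, the equations $f_1=\dots=f_p=0$, and an equation $f_0c=1$ with a new unknown $c$. Then $\Sol(S)$ is the graph of a regular map on the open subset $U$ of $V\cap\{\Phi_n\neq0\}$ where $f_0\neq0$ and no squared term equals $\pm1/2$. At a point of degree at most $D$ all terms of the program have non-negative valuation, so the point lies in $U$.
\end{proof}

\subsection{Integral points}
Let $A=\Z[1/6]$. We cannot use~\eqref{eq:Square} over $A$, since the $c_i$ need not lie in $A$. We clear the denominators by a factor $v^2-1$ with $v$ a unit. Units congruent to $1$ are used in a similar way by Lipshitz~\cite{Lipshitz}.

\begin{lemma}\label{lemma:SquareIntegral}
There is an elementary system in $s$, $t$ and some auxiliary unknowns which, for given $s,t\in A$, has a solution in $A$ if and only if $s=t^2$.
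\end{lemma}
\begin{proof}
Introduce unknowns $v,v'$ with $vv'=1$. By~\eqref{eq:Identities}, $d(v)$ is then given by a word. Introduce an unknown $e$ and require that
\begin{equation}
w\,d(v)x(1)d(v)^{-1}x(-1-e)\,w^{-1}
\end{equation}
be upper triangular. This says that $e=v^2-1$.

Let $\kappa=W(\xi)\infty\in\C\cup\{\infty\}$ be a point given by a word $W$, and let $c$ be an unknown. Denote by $\mathcal F(\kappa,c)$ the condition that $W(\xi)^{-1}x(-c)d(v)W(\xi)$ be upper triangular. It says that $\kappa$ is fixed by $z\mapsto v^2z-c$. Thus,
\begin{equation}\label{eq:Fixed}
\mathcal F(\kappa,c)\iff c=e\kappa,\qquad\text{provided that }\kappa\neq\infty.
\end{equation}
For $L$ and $L'$ as in Lemma~\ref{lemma:Basic}, the following points are given by words:
\begin{equation}
\frac1L=y(-L)\infty,\qquad\frac{L'}{1+LL'}=y(-L)x(L')w\infty.
\end{equation}
We may therefore complete the system with new unknowns $c_1,\dots,c_6,f,f',g$ and the conditions
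\begin{gather}
\mathcal F\Big(\frac1{1+5t},c_1\Big),\quad\mathcal F\Big(\frac1{1-5t},c_2\Big),\quad\mathcal F\Big(\frac1{1-25s},c_3\Big),\quad c_1+c_2=2c_3,\label{eq:First}\\
f=15+35f',\quad\mathcal F\Big(\frac1f,c_4\Big),\quad\mathcal F\Big(\frac g{1+fg},c_5\Big),\quad(c_4-c_5)c_6=1.\label{eq:Second}
\end{gather}
The first equation of~\eqref{eq:Second} says that $f\equiv0\bmod5$ and $f\equiv1\bmod7$.

Suppose that we have a solution in $A$. Each of the five denominators is $1$ modulo $5$ or modulo $7$, hence nonzero, so~\eqref{eq:Fixed} applies. By~\eqref{eq:Second}, $c_4-c_5=e/(f(1+fg))$ is a unit, so $e\neq0$. Dividing the last equation of~\eqref{eq:First} by $e$ now gives $2/(1-25t^2)=2/(1-25s)$. Hence $s=t^2$.

Conversely, suppose that $s=t^2$. The ring $A/5(1-25s)A$ is finite and $2$ is a unit in it. Hence there is a power $v>1$ of $2$ such that $e=v^2-1$ is divisible by $5(1-25s)$. Then~\eqref{eq:First} holds with $c_1,c_2,c_3\in A$. Write $e=5^ke_0$, with $k\geq1$ and $e_0$ prime to $5$. Since $3$ is a primitive root modulo $7$, we can choose $f=3^i5^k\equiv1\bmod7$. Since $2$ is a primitive root modulo $5^k$, we can choose $j$ with $2^je_0\equiv1\bmod5^k$. Then $2^je_0=1+fg$ for some $g\in A$. The elements $c_4=e/f$ and $c_5=eg/(1+fg)$ lie in $A$, and their difference is the unit $2^{-j}3^{-i}$. Thus~\eqref{eq:Second} holds as well.
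\end{proof}

\begin{proposition}\label{prop:EncodeRing}
Given an integer polynomial $f$, one can compute an elementary system which has a solution in $\Z[1/6]$ if and only if $f$ has a zero over $\Z[1/6]$.
\end{proposition}
\begin{proof}
Choose a program containing $f$, use Lemma~\ref{lemma:SquareIntegral} for each squaring, and set the unknown belonging to $f$ equal to zero.
\end{proof}

\section{Summary of the proofs of main results}
\begin{proof}[Proof of Theorem~\ref{thm:Groups}]
By Gonz\'alez-Acu\~na~\cite{GA} and Johnson~\cite{Johnson}, there is an epimorphism from a knot group onto $\Gamma$ taking $\mu$ to $\gamma$. Apply Theorem~\ref{thm:Realization}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Universal}]
Let $S$ and $U\cong\Sol(S)\subset\mathbb A^r$ be given by Proposition~\ref{prop:EncodeField}, and let $K$ and $M$ be given by Proposition~\ref{prop:Manifolds}. Let $\X$ be $\X(K)$ or $\X(M)$. By property (i), taking the character of $\tau_\xi$ defines a morphism $\Sol(S)\to\X$ over $\Q$. By (ii), there is a morphism $\X\to\mathbb A^r$ whose composition with it is the inclusion of the closed subset $\Sol(S)$. Hence $\Sol(S)\to\X$ is a closed embedding. By (iv), its image contains all points of degree at most $D$. The remaining statements follow from (i) and (iii).
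\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Fields}]
Given a polynomial, apply Theorem~\ref{thm:Universal} to its zero set with $D=[F:\Q]$. This reduces (i) to (ii) and (iii), and by Lemma~\ref{lemma:Ptolemy} also to (iv). Conversely, each of (ii)--(iv) asks for an $F$-point on a computable variety of representations or characters. By Lemma~\ref{lemma:Form}, finitely many polynomials vanish simultaneously at an $F$-point if and only if a single one does. A condition $f\neq0$ may be written as $fc=1$. Each of the problems therefore reduces to (i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Integral}]
Given an integer polynomial $f$, let $S$ be as in Proposition~\ref{prop:EncodeRing}, and let $K$ and $M$ be as in Proposition~\ref{prop:Manifolds} with $D=1$. If $S$ has a solution $\xi$ in $\Z[1/6]$, then $\tau_\xi$ takes values in $\SL(2,\Z[1/6])$ by (i). Conversely, a parabolic representation of $K$, or a non-trivial representation of $M$, in $\SL(2,\Z[1/6])$ has degree $1$. By (iv) it is conjugate to some $\tau_\xi$, and by (ii) the $\xi_i$ lie in $\Z[1/6]$.

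Either algorithm would thus decide whether $f$ has a zero over $\Z[1/6]$. This is impossible by Matiyasevich's theorem~\cite{Matiyasevich}, since $\Z$ is Diophantine in $\Z[1/6]$ by work of Robinson~\cite{Robinson} (see also~\cite{Shlapentokh}).
\end{proof}

\begin{remark}
It follows that no computable function of the size of a triangulation bounds the height of the smallest non-trivial representation of a closed hyperbolic homology sphere in $\SL(2,\Z[1/6])$, when one exists.
\end{remark}

\section{Examples}
\subsection{Twist knots}
Let $K$ be the unknot, drawn so that the tangle outside the twisting ball is a single clasp. The knots $K_{0,k}$ are twist knots. The group $H$ is free on $a$ and $a'$, and $h_0$ is conjugate to their commutator or its inverse. Hence $X_0-2=\langle v,v'\rangle^4=(Y-2)^2$, and Lemma~\ref{lemma:NonVertical} holds with $j=0$. With $t=Y-2$, equation~\eqref{eq:TwistEquation} shows that a parabolic representation of $K_{0,\pm k}$ satisfies
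\begin{equation}
t^3\,U_k(2+t^2)^2=1.
\end{equation}
For $k=1$ the root $t=1$ belongs to the trefoil, and the roots of $t^2+t+1$ belong to the figure-eight knot. The unknot has no parabolic representations. Proposition~\ref{prop:Twist} thus says that for large $k$ divisible by $N$, the knot $K_{0,k}$ has none of degree at most $D$.

\subsection{A single trace field}
The equation $\xi(\xi-1)=1$ is an elementary system. For every $D\geq2$, Proposition~\ref{prop:Manifolds} gives a hyperbolic knot and a hyperbolic homology sphere with exactly two parabolic, respectively non-trivial, characters of degree at most $D$. The two are Galois conjugate and have trace field $\Q(\sqrt5)$. Taking $V$ to be zero-dimensional in Theorem~\ref{thm:Universal}, one can prescribe any finite list of number fields in the same way.

\subsection{Failure of the Hasse principle}
Let $V$ be Selmer's cubic $3x_0^3+4x_1^3+5x_2^3=0$, which has points over $\R$ and over every $\Q_p$, but not over $\Q$~\cite{Selmer}. Apply Theorem~\ref{thm:Universal} with $D=3$. Since $V$ has points of degree $3$, the open set $U$ is non-empty, so it omits only finitely many points of $V$. Since $V$ is smooth, it has infinitely many points over each completion of $\Q$. We obtain a closed hyperbolic homology sphere with non-trivial representations in $\SL(2,\R)$ and in $\SL(2,\Q_p)$ for every prime $p$, but with none in $\SL(2,\Q)$.

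\end{document}
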